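\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, mathtools}
\usepackage{hyperref}
\usepackage{geometry}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\def\Ric{\operatorname{Ric}}
\def\Rm{\mathrm{Rm}}
\def\Rmo{\mathring{\mathrm{Rm}}}
\def\Vol{\operatorname{Vol}}
\def\cR{\mathcal{R}}
\def\R{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\e{\varepsilon}

\begin{document}

\title[Sharp gap theorems for curvature concentration]{Sharp gap theorems for four-manifolds with bounded curvature concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the optimal constant in the topological gap theorem for curvature concentration in dimension four. A complete non-collapsed four-manifold with finite asymptotic volume ratio $\theta$ and $\int|\Rm|^2\leq 32\pi^2\theta$ is diffeomorphic to $\R^4$, unless it is a quotient of the Schwarzschild metric. More generally, we classify all diffeomorphism types that occur below $64\pi^2\theta$. Their least energies are $64\pi^2\theta(1-1/k)$, $k=1,2,\dots$, and the minimizers are exactly the quotients of Brill--Lindquist metrics. Neither a curvature sign nor a Sobolev inequality is assumed. A sharp Sobolev inequality is part of the conclusion.
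\end{abstract}

\maketitle

\section{\bf Introduction}\label{sec:intro}

The \emph{curvature concentration} $\|\Rm\|_{L^{n/2}}$ of a Riemannian manifold $(M^n,g)$ is invariant under scaling, and a basic problem is to find how much of it is needed to create topology. That some definite amount is needed is the gap phenomenon. It underlies the compactness theory of Einstein metrics \cite{And,BKN}. Under Ricci lower bounds it was studied by Cheeger \cite{Che} using elliptic methods, and by Chan--Huang--Lee \cite{CHL} using the Ricci flow.

Lee and Lee \cite{LL} removed the Ricci bound by a local smoothing theorem. They showed that a complete manifold with a Euclidean-type Sobolev inequality, an upper bound on volume ratios and sufficiently small curvature concentration is diffeomorphic to $\R^n$. Huang and Peng \cite{HP} then dispensed with the volume bound. These results are perturbative. The threshold depends implicitly on the Sobolev constant, and they do not say which topology appears first, or at what cost.

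In this work we answer these questions in dimension four. We write $W$, $E$ and $\cR$ for the Weyl, traceless Ricci and scalar curvatures, and use the full tensor norms, so that
$$|\Rm|^2=|\Rmo|^2+\tfrac16\cR^2,\qquad |\Rmo|^2:=|W|^2+2|E|^2.$$
Manifolds are connected unless otherwise stated, and need not be orientable. We say that a complete $(M^4,g)$ has \emph{Euclidean volume growth} if
\begin{equation}\label{eqn:EVG}
\inf_{x\in M,\,s>0}\frac{\Vol B(x,s)}{s^4}>0\qquad\text{and}\qquad \theta:=\limsup_{s\to\infty}\frac{\Vol B(p,s)}{\omega_4s^4}<\infty,
\end{equation}
where $\omega_4=\pi^2/2$ and $p$ is any point. The hypotheses of the gap theorem \cite[Theorem 1.4]{LL} imply \eqref{eqn:EVG}. The value of the infimum in \eqref{eqn:EVG} enters none of our thresholds.

\begin{thm}\label{thm:gap}
Let $(M^4,g)$ be a complete manifold with Euclidean volume growth. If
$$\int_M|\Rm|^2\leq 32\pi^2\theta,$$
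then either $M$ is diffeomorphic to $\R^4$, or equality holds and $(M,g)$ is isometric to a finite quotient of a Schwarzschild metric $\left(\R^4\setminus\{0\},(1+m|x|^{-2})^2g_{\R^4}\right)$, $m>0$.
\end{thm}

This is the first of an infinite sequence of gaps. For a non-empty finite set $F\subset \bS^4\subset\R^5$ and numbers $m_q>0$, the \emph{Brill--Lindquist metric}
\begin{equation}\label{eqn:BL}
\Big(\sum_{q\in F}m_q|x-q|^{-2}\Big)^2g_{\bS^4}\qquad\text{on }\bS^4\setminus F
\end{equation}
is scalar-flat and has $|F|$ asymptotically Euclidean ends. It is flat if $|F|=1$ and Schwarzschild if $|F|=2$. Our main result is the following classification.

\begin{thm}\label{thm:main}
Let $(M^4,g)$ be a complete manifold with Euclidean volume growth and $\int_M|\Rm|^2<\infty$. Suppose that
$$\int_M|\Rmo|^2<64\pi^2\theta.$$
Then the following hold.
\begin{enumerate}
\item $M$ is diffeomorphic to $(\bS^4\setminus F)/G$, where $F$ is a set of $k\geq1$ points and $G\subset O(5)$ is a finite group which preserves $F$ and acts freely on its complement. Moreover, $\theta=k/|G|$.
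\item We have
\begin{equation}\label{eqn:identity}
\int_M|\Rmo|^2=64\pi^2\theta\left(1-\frac1k\right)+\int_M\left(2|W|^2+\frac16\cR^2\right).
\end{equation}
\item The last integral vanishes if and only if the universal cover of $(M,g)$ is isometric to a Brill--Lindquist metric.
\end{enumerate}
\end{thm}

Every manifold in (1) carries a quotient of \eqref{eqn:BL}, for instance with all $m_q$ equal. Thus, if we minimize $\theta^{-1}\int|\Rm|^2$ over the metrics with Euclidean volume growth on a given smooth manifold, the infima below $64\pi^2$ are exactly the numbers $64\pi^2(1-1/k)$, and they are attained. The bound $64\pi^2\theta$ is optimal: it is attained on both $\mathbb{CP}^2\setminus\{\mathrm{pt}\}$ and $(\bS^1\times\bS^3)\setminus\{\mathrm{pt}\}$; see Remark~\ref{rem:sharp}. Note also that no smallness is required of the scalar curvature.

The Sobolev constant is absent from these statements because the traceless Ricci curvature controls it.

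\begin{thm}\label{thm:sob}
Let $(M^4,g)$ be a complete manifold with Euclidean volume growth and $\int_M|\Rm|^2<\infty$. Suppose that
$$\delta:=\theta-\frac1{32\pi^2}\int_M|E|^2>0.$$
Then for all $u\in C_c^\infty(M)$,
\begin{equation}\label{eqn:sob}
\int\left(6|\nabla u|^2+\cR u^2\right)\geq\left(384\pi^2\delta+\|\cR\|_{L^2}^2\right)^{1/2}\|u\|_{L^4}^2.
\end{equation}
Moreover, $M$ has at most $\theta/\delta$ ends, and every finite connected cover of $M$ has degree at most $1/\delta$. In particular, $\delta\leq1$ and $b_1(M)=0$.
\end{thm}

By H\"older's inequality, \eqref{eqn:sob} gives a Euclidean-type Sobolev inequality with an explicit constant. For Ricci-flat metrics this is the sharp constant of Balogh--Krist\'aly \cite{BK}; see also Brendle \cite{Bre}. For the metrics \eqref{eqn:BL} one has $\delta=1$, and both \eqref{eqn:sob} and the bound on the number of ends are sharp.

Our arguments are local, and so they also apply to the limit spaces of \cite[Theorem 1.3]{LL}. They give the least amount of curvature that must concentrate at a point where topology is lost.

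\begin{thm}\label{thm:compact}
Let $(M_i^4,g_i)$ be closed manifolds with uniformly bounded diameter and $\int|\Rm|^2$. Assume that $vs^4\leq\Vol B(y,s)\leq v^{-1}s^4$ for some $v>0$ and all $y\in M_i$, $s\leq1$. Suppose that $M_i\to Z$ in the Gromov--Hausdorff topology, and that $d\mathrm{vol}_{g_i}\to\mathfrak m$ and $|\Rmo|^2d\mathrm{vol}_{g_i}\to\mu$ weakly. Let $z_i\to z\in Z$, and suppose that
$$\mu(\{z\})<32\pi^2\theta(z),\qquad\text{where }\ \theta(z):=\limsup_{s\to0}\frac{\mathfrak m(B(z,s))}{\omega_4s^4}.$$
Then there are arbitrarily small $s>0$ such that, for all large $i$, some domain $\Omega_i$ diffeomorphic to the closed four-ball satisfies $B(z_i,2s)\subseteq\Omega_i\subseteq B(z_i,4s)$.
\end{thm}

Connected sums along shrinking Schwarzschild necks show that this constant is optimal too.

The closest earlier result is the conformally invariant sphere theorem of Chang--Gursky--Yang \cite{CGY}, for closed manifolds with \emph{positive} Yamabe constant. We follow the proof of it given by Chen--Zhu \cite{CZ}, which passes through positive isotropic curvature, and we use the orbifold classification of Chen--Tang--Zhu \cite{CTZ}. For scalar-flat asymptotically locally Euclidean metrics, whose Yamabe constant is automatically positive, Gauss--Bonnet constraints appear in \cite[Section 7]{TV05} and \cite{Ses}.

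Two difficulties are specific to our setting. First, no sign is given for the Yamabe constant. We observe that each conical end adds a definite amount to a conformal invariant, and that this surplus is incompatible with a non-positive Yamabe constant (Proposition~\ref{prop:yamabe}). Second, an $L^2$ bound gives no pointwise decay of curvature, so there is no smooth conformal compactification to work on. We therefore make the ends exactly flat, at arbitrarily small cost in $\int|\Rm|^2$, by evaluating the flow of \cite{LL} at a time that varies from point to point. This is close in spirit to the local Ricci flow of Yang \cite{Yan}. The first step is special to dimension four, and we obtain no sharp constant in other dimensions.

Section~\ref{sec:flat-ends} contains the estimates for spaces with flat ends, and Section~\ref{sec:flatten} the flattening construction. In Section~\ref{sec:limits} we describe the structure at infinity and prove Theorem~\ref{thm:compact}. Theorems~\ref{thm:gap}, \ref{thm:main} and \ref{thm:sob} are proved in Section~\ref{sec:gap}.

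\section{\bf A priori estimates on orbifolds with flat ends}\label{sec:flat-ends}

In this section, orbifolds are connected, four-dimensional and have finitely many singular points. For a closed Riemannian orbifold, put
$$Q(u):=\int\left(6|\nabla u|^2+\cR u^2\right),\qquad Y:=\inf_{u\neq0}\frac{Q(u)}{\|u\|_{L^4}^2},\qquad \kappa:=\int\left(\cR^2-12|E|^2\right).$$
The Yamabe constant $Y$ is conformally invariant. So is $\kappa$, since the Gauss--Bonnet integrand is a constant multiple of $|W|^2+\frac16(\cR^2-12|E|^2)$. On the round sphere, $\kappa=Y^2=384\pi^2$.

The following lemma is well known for manifolds; see Gursky \cite{Gur}. We include a proof because Yamabe minimizers need not exist on orbifolds.

\begin{lma}\label{lma:kappa}
On a closed orbifold, $\kappa\leq Y^2$. Moreover, $Y\leq(384\pi^2/|\Gamma|)^{1/2}$ for the local group $\Gamma$ of any point.
\end{lma}

\begin{proof}
Normalize the volume of the metric $g$ to be one. For $2<q<4$, let $u_q>0$ minimize $Q$ subject to $\|u\|_{L^q}=1$, and let $Y_q=Q(u_q)$. Then $-6\Delta u_q+\cR u_q=Y_qu_q^{q-1}$, so $u_q^2g$ has scalar curvature $Y_qu_q^{q-4}$. Computing $\kappa$ in this metric and using $0<2q-4<q$, we obtain
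$$\kappa\leq Y_q^2\int u_q^{2q-4}\leq Y_q^2.$$

It suffices to show that $Y_q\to Y$ as $q\to4$. Fixed test functions give $\limsup Y_q\leq Y$. Also $Y_q\geq Y\|u_q\|_{L^4}^2$ and $\|u_q\|_{L^4}\geq1$, which settles the case $Y\geq0$. If $Y<0$, then $Y_q\leq Y/2$ for $q$ near $4$, and the maximum principle gives $\max u_q^{q-2}\leq2\max|\cR|/|Y|$. Hence $1\leq\|u_q\|^4_{L^4}\leq(\max u_q)^{4-q}\to1$, and again $Y_q\to Y$.

The second assertion follows by concentrating radial, almost extremal functions for the Euclidean Sobolev inequality in an orbifold chart.
\end{proof}

A \emph{flat cone} is a disjoint union $\mathcal C=\coprod_{a=1}^\ell(\R^4\setminus\{0\})/\Gamma_a$, where $\ell\geq1$ and each $\Gamma_a\subset O(4)$ is finite and acts freely on $\bS^3$. Its \emph{density} is $\sum_a|\Gamma_a|^{-1}$. A complete orbifold $(N,h)$ has \emph{flat ends} if, outside a compact set, it is isometric to the part $\{|x|>\rho\}$ of a flat cone. We denote the density of that cone by $\theta(N)$ and put
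$$\delta(N):=\theta(N)-\frac1{32\pi^2}\int_N|E|^2.$$
If $N$ is a manifold, the Gauss--Bonnet formula with boundary gives
\begin{equation}\label{eqn:GB}
\int_N\left(|W|^2-2|E|^2+\frac16\cR^2\right)=32\pi^2\big(\chi(N)-\theta(N)\big).
\end{equation}

Choose a smooth radial function $\varphi>0$ on $\R^4$ which equals $1$ for $|x|\leq2\rho$ and $2/(1+|x|^2)$ for large $|x|$. Regard it as a function on the ends of $N$, extended by $1$. Then $\varphi^2h$ extends to a smooth metric on the closed orbifold $\hat N$ obtained by adding to the $a$-th end a point with local group $\Gamma_a$. Likewise $\varphi^2g_{\R^4}$ extends to a metric on $\bS^4$ in the round conformal class. The $a$-th end therefore contributes $384\pi^2/|\Gamma_a|$ to $\kappa(\hat N)$, and
\begin{equation}\label{eqn:surplus}
\kappa(\hat N)=\int_N\left(\cR^2-12|E|^2\right)+384\pi^2\theta(N)=\|\cR\|_{L^2(N)}^2+384\pi^2\delta(N).
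\end{equation}
Here and below, integrals over $N$ refer to $h$.

\begin{prop}\label{prop:yamabe}
Let $N$ be an orbifold with flat ends and $\delta=\delta(N)>0$. Then
\begin{enumerate}
\item $Y(\hat N)\geq\big(384\pi^2\delta+\|\cR\|^2_{L^2(N)}\big)^{1/2}$, and \eqref{eqn:sob} holds on $N$;
\item $\delta\leq|\Gamma|^{-1}$ for the local group $\Gamma$ of any point of $\hat N$;
\item every finite connected orbifold cover of $N$ or of $\hat N$ has degree at most $1/\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Functions vanishing near the added points are dense in $W^{1,2}(\hat N)$. By conformal invariance, $Y=Y(\hat N)$ is thus the infimum of $Q(u)/\|u\|_{L^4}^2$ over $C_c^\infty(N)$, computed with $h$. H\"older's inequality now gives
$$Y\geq-\|\cR\|_{L^2(N)}.$$
On the other hand, Lemma~\ref{lma:kappa} and \eqref{eqn:surplus} give
$$Y^2\geq\|\cR\|_{L^2(N)}^2+384\pi^2\delta>\|\cR\|^2_{L^2(N)}.$$
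Together these force $Y>0$, and (1) follows. Then (2) follows from the upper bound in Lemma~\ref{lma:kappa}.

A connected cover $N'\to N$ of degree $d$ has flat ends and $\delta(N')=d\delta$. Applying (2) to $N'$ gives $d\delta\leq1$. Since a connected cover of $\hat N$ restricts to one of $N$, this proves (3).
\end{proof}

We next recall the classification that we need. An \emph{orbifold connected sum} of finitely many orbifolds is formed by choosing pairs of points with conjugate local groups, removing disjoint cone neighborhoods of them, and identifying the paired boundaries by diffeomorphisms.

\begin{thm}[{\cite[Theorem 2.1]{CTZ}}]\label{thm:CTZ}
A closed four-orbifold with isolated singularities and positive isotropic curvature is diffeomorphic to an orbifold connected sum of finitely many orbifolds $\bS^4/G_i$ with isolated singularities, where $G_i\subset O(5)$ is finite.
\end{thm}

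\begin{prop}\label{prop:spherical}
Let $N$ be an orbifold with flat ends and $\int_N|\Rmo|^2<64\pi^2\theta(N)$. Then $\hat N$ is diffeomorphic to $\bS^4/G$ for some $G\subset O(5)$ with $|G|\leq1/\delta(N)$.
\end{prop}

\begin{proof}
The hypothesis says that $6\int_N|W|^2<384\pi^2\delta(N)$. Hence $\delta(N)>0$, and Proposition~\ref{prop:yamabe} gives $\|\sqrt6\,W\|_{L^2(\hat N)}<Y(\hat N)$.

We first argue as in \cite{CZ}. Choose a smooth $w\geq\sqrt6|W|$ on $\hat N$ with $\|w\|_{L^2}<Y(\hat N)$. By H\"older's inequality, the first eigenvalue of $-6\Delta+\cR-w$ is positive. Multiplying the metric by the square of a first eigenfunction, we obtain a metric with $\cR>\sqrt6|W|$. The Weyl operators on $\Lambda^\pm$ are trace-free $3\times3$ matrices whose squared norms add up to $|W|^2/4$. Their eigenvalues are therefore at most $|W|/\sqrt6<\cR/6$. This is positivity of the isotropic curvature, so Theorem~\ref{thm:CTZ} applies to $\hat N$.

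By van Kampen's theorem, the orbifold fundamental group $\pi$ of $\hat N$ is the fundamental group of a finite graph of groups. The vertex groups are the $G_i$, and the edge groups are the local groups at the paired points. Thus $\pi$ is virtually free \cite[II.2.6]{Ser}. By Proposition~\ref{prop:yamabe}(3), its subgroups of finite index have bounded index, so $\pi$ is finite.

It follows that $\pi$ fixes a vertex of the Bass--Serre tree. Hence the graph is a tree with a root, and the group of any other vertex equals the group of the edge leading from it toward the root. Consider a leaf $\bS^4/G_i$ other than the root. Its group fixes the point at which the sum is taken, so removing the cone neighborhood leaves $D^4/G_i$. Summing with this leaf therefore only reglues a cone by a diffeomorphism of $\bS^3/G_i$. Such a diffeomorphism is isotopic to an isometry \cite{McC}, so the leaf can be discarded. By induction, $\hat N$ is diffeomorphic to the root $\bS^4/G$. The bound on $|G|$ is Proposition~\ref{prop:yamabe}(3).
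\end{proof}

\begin{cor}\label{cor:flat-case}
Conclusions (1) and (2) of Theorem~\ref{thm:main} hold for a manifold $N$ with flat ends and $\int_N|\Rmo|^2<64\pi^2\theta(N)$. If $k=1$, then $G$ is trivial and $\hat N$ is diffeomorphic to $\bS^4$.
\end{cor}

\begin{proof}
Let $F\subset\bS^4$ be the preimage of $\hat N\setminus N$. Since $N$ is a manifold, $G$ acts freely outside $F$. We have $k=\sum_a|G|/|\Gamma_a|=|G|\theta(N)$ and $\chi(N)=(2-k)/|G|$. Substituting these in \eqref{eqn:GB} gives \eqref{eqn:identity}. If $F=\{q\}$, then $G$ fixes $-q\notin F$, and so it is trivial.
\end{proof}

\section{\bf Local flattening using Ricci flow}\label{sec:flatten}

In this section we replace almost flat regions by exactly flat ones. We call a ball $B$ in a four-manifold a \emph{Sobolev ball} if
$$\|u\|_{L^4}^2\leq\|\nabla u\|^2_{L^2}\qquad\text{for all }u\in C_c^\infty(B).$$
The optimal Euclidean inequality is stronger by the factor $(384\pi^2)^{1/2}/6>10$. In particular, all sufficiently small balls around a given point are Sobolev balls.

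We use the smoothing theorem of Lee--Lee together with estimates of Huang--Peng. Balls without a subscript refer to the initial metric.

\begin{prop}[\cite{LL,HP}]\label{prop:flow}
There are universal constants $\e_0,T_0,C_0>0$ with the following property. Let $(M^4,g)$ be complete, let $K\subseteq M$ be compact, and let $0<\e\leq\e_0$. Suppose that whenever $d(x,K)<50$, the ball $B(x,1)$ is a Sobolev ball and $\|\Rm\|_{L^2(B(x,1))}\leq\e$. Then $\Vol B(x,s)\leq C_0s^4$ for these $x$ and all $s\leq1$. Moreover, there is a smooth Ricci flow $g(t)$, $t\in[0,T_0]$, on $U=\{d(\cdot,K)<40\}$ with $g(0)=g$ such that, for all $x\in K$ and $t\in(0,T_0]$,
\begin{enumerate}
\item $|\Rm(g(t))|\leq C_0t^{-1}$ and $\mathrm{inj}(g(t))\geq C_0^{-1}\sqrt t$ on $B(x,35)$;
\item $|\Rm(x,t)|\leq C_0(\e t^{-1}+t)$;
\item $|d_{g(t)}(y,z)-d_g(y,z)|\leq C_0t^{1/7}$ for $y,z\in B(x,1)$, and $B_{g(t)}(x,s-C_0\sqrt t)\subseteq B(x,s)$ for $s\leq 35$;
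\item $\int_{B(x,1/4)}|\Rm(g(t))|^2\,d\mathrm{vol}_{g(t)}\leq C_0$.
\end{enumerate}
\end{prop}

\begin{proof}
The volume bound is \cite[Theorem 1.1]{HP}. Given this, \cite[Theorem 1.1]{LL} provides the flow, the estimates (1), a lower bound on the local entropy, and the bound
\begin{equation}\label{eqn:LL}
\|\Rm(g(t))\|_{L^2(B_{g(t)}(y,1/2))}\leq C(\e+t^{1/2}),\qquad y\in U.
\end{equation}
That theorem is stated on a ball $B(x_0,1+\bar r)$ of arbitrary radius. Its proof uses the concentric balls $U_r=B(x_0,r)$ only through their relative compactness and the inclusions $B(y,s)\subseteq U_{r+s}$ for $y\in U_r$. It therefore applies word for word to the sets $U_r=\{d(\cdot,K)<r\}$.

With these estimates, (2) is \cite[Lemma 3.2]{HP} with $m=1$. The upper bound for $d_{g(t)}$ in (3) is \cite[Lemma 3.1]{HP} with $p=2$. The rest of (3) is the shrinking balls lemma \cite[Corollary 3.3]{ST}. Finally, (4) follows from (3) and \eqref{eqn:LL} after decreasing $T_0$.
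\end{proof}

Let $(M_i^4,g_i,p_i)$ be complete pointed manifolds, and write $A_i(a,b)=\{a<d(p_i,\cdot)<b\}$. We call the sequence \emph{admissible} if
\begin{enumerate}
\item[(a)] there are $v>0$ and $L_i\to\infty$ such that $\Vol B(x,s)\geq vs^4$ for all $x\in M_i$ and $s\leq L_i$;
\item[(b)] $\limsup_i\Vol B(p_i,s)$ is finite for every $s>0$, and tends to $0$ as $s\to0$;
\item[(c)] $\int_{A_i(a,b)}|\Rm|^2\to0$ for all $0<a<b$;
\item[(d)] for all $0<a<b$ there is $\rho>0$ such that, for large $i$, every ball of radius $\rho$ centered in $A_i(a,b)$ is a Sobolev ball.
\end{enumerate}
We will see in Lemma~\ref{lma:eps} that (d) is redundant. By (a) and (b), a subsequence converges in the pointed Gromov--Hausdorff topology to a proper length space $(X,o)$. We put $r=d(o,\cdot)$, and we pass to further subsequences when needed.

\begin{prop}\label{prop:flatten}
Let $(X,o)$ be the limit of an admissible sequence. Then $X\setminus\{o\}$ is a possibly disconnected flat Riemannian manifold, and for every $s>0$,
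$$\Vol B(p_i,s)\to V(s):=\Vol\{0<r<s\}.$$
Moreover, let $0<a<b$ and let $D\subset\{a<r<b\}$ be compact. Then there are smooth metrics $h_i$ on $M_i$, and embeddings $\phi_i$ of a neighborhood of $\{a\leq r\leq b\}$ into $M_i$, such that
\begin{enumerate}
\item the image of $\phi_i$ contains $A_i(a,b)$, and $d_{g_i}(p_i,\phi_i(\cdot))\to r$ uniformly;
\item $\phi_i^*h_i$ is the flat metric $g_X$ near $D$, and $h_i=g_i$ outside $A_i(a,b)$;
\item $\int_{A_i(a,b)}|\Rm(h_i)|^2\,d\mathrm{vol}_{h_i}\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof, $C$ denotes constants independent of $i$. Let $K_i$ be the closure of $A_i(a/2,2b)$. By (c) and (d), after a rescaling independent of $i$, Proposition~\ref{prop:flow} applies to $K_i$ with $\e=\e_i\to0$. Let $g_i(t)$ be the resulting flow, scaled back. Put $T_i=\e_i^{1/2}$ and $\bar g_i=g_i(T_i)$.

By (a) and (b), $K_i$ is covered by a bounded number of balls of any fixed radius. Proposition~\ref{prop:flow}(4) therefore gives
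\begin{equation}\label{eqn:energy-t}
\int_{K_i}|\Rm(g_i(t))|^2\,d\mathrm{vol}_{g_i(t)}\leq C,\qquad 0\leq t\leq T_i.
\end{equation}
Since $\partial_td\mathrm{vol}=-\cR\,d\mathrm{vol}$, H\"older's inequality shows that $|\Vol_{\bar g_i}(S)^{1/2}-\Vol_{g_i}(S)^{1/2}|\leq CT_i$ for every Borel set $S\subseteq K_i$. By Proposition~\ref{prop:flow}(2) and (3), we have $\sup_{K_i}|\Rm(\bar g_i)|\to0$, and the distance functions of $\bar g_i$ and $g_i$ differ by $o(1)$ on balls of a fixed radius.

In particular, $\bar g_i$ is non-collapsed at a fixed scale. By \cite{CGT}, its injectivity radius is bounded below at a definite distance from $\partial K_i$. The local Cheeger--Gromov compactness theorem now shows that $X$ is a flat manifold near $\{a\leq r\leq b\}$. It also provides embeddings $\phi_i$ satisfying (1), with
\begin{equation}\label{eqn:C1}
\phi_i^*\bar g_i\to g_X\quad\text{in }C^1.
\end{equation}
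The level sets of $r$ have measure zero, since $|\nabla r|=1$ almost everywhere. Hence $\Vol_{g_i}A_i(a,b)\to\Vol\{a<r<b\}$. As $a$ and $b$ are arbitrary, the first assertions follow using (b).

It remains to join $\bar g_i$ to $g_i$. These metrics need not be uniformly equivalent, so we interpolate along the flow. We drop the index $i$ and set
$$P(x,t):=\left(|\Rm|+t^{1/2}|\nabla\Rm|+t|\nabla^2\Rm|\right)(x,t).$$

\begin{claim}\label{claim:P}
For $0<t\leq T$, we have $\int_{A(a,b)}P(\cdot,t)^2\,d\mathrm{vol}_{g(t)}\leq C$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:P}]
By Proposition~\ref{prop:flow}(1) and Shi's estimates, the flow on $B_{g(t)}(x,\sqrt t)\times[t/2,t]$ has bounded geometry of all orders at the scale $\sqrt t$. Regard $\partial_t\Rm=\Delta\Rm+\Rm*\Rm$ as a linear system, with one factor of $\Rm$ as a coefficient. Interior parabolic estimates give
$$P(x,t)^2\leq Ct^{-3}\int_{t/2}^t\int_{B_{g(t)}(x,\sqrt t)}|\Rm(g(s))|^2\,d\mathrm{vol}_{g(s)}\,ds.$$
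These balls lie in $K$, and $g(t)$-balls of radius $\sqrt t$ centered in $K$ have volume at most $Ct^2$. Integrating in $x$ and using Fubini's theorem and \eqref{eqn:energy-t} proves the claim.
\end{proof}

Fix $f\in C_c^\infty(\{a<r<b\})$ with $0\leq f\leq3$ and $f=3$ near $D$. Transplant it to $M$ by $\phi$ and extend it by zero. For large $i$ its support lies in $A(a,b)$.

\begin{claim}\label{claim:f}
For $0<t\leq T$, we have $|df|_{g(t)}\leq Ct^{-1/4}$ and $|\nabla_{g(t)}^2f|_{g(t)}\leq Ct^{-3/4}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:f}]
By \eqref{eqn:C1}, both quantities are bounded at $t=T$. For large $i$, Proposition~\ref{prop:flow}(2) gives $|\Ric|\leq1/(4t)$ on $K\times(0,T]$. Hence $g(t)\geq(t/s)^{1/2}g(s)$ for $t\leq s\leq T\leq1$, which implies the first bound. The time derivative of the connection at time $s$ is bounded by $C|\nabla\Ric|\leq Cs^{-3/2}$. Therefore
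\begin{equation*}
|\nabla^2_{g(t)}f|_{g(t)}\leq Ct^{-1/2}+C\int_t^T(s/t)^{1/2}s^{-3/2}s^{-1/4}\,ds\leq Ct^{-3/4}.\qedhere
\end{equation*}
\end{proof}

Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ exactly on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Put $\eta(s)=T\zeta(T^{-1/4}s)^4$. For $c\in[1,2]$, define
$$\tau:=\eta(f-c),\qquad h^c(x):=g(x,\tau(x)).$$
This is a smooth metric on $M$. It agrees to infinite order with $g$ on $\{f\leq c\}$, and with $\bar g$ on $\{f\geq c+T^{1/4}\}$.

Let $x$ lie in the remaining layer $Z_c=\{c<f<c+T^{1/4}\}$. Put $t=\tau(x)>0$ and compute with respect to $g(t)$. Since $|\eta'|\leq C\eta^{3/4}$ and $|\eta''|\leq C\eta^{1/2}$, Claim~\ref{claim:f} gives $|d\tau|^2\leq Ct$ and $|\nabla^2\tau|\leq C$ at $x$. At this point we have $h^c=g(t)$, $\nabla h^c=-2\,d\tau\otimes\Ric$, and
$$|\nabla^2h^c|\leq C\left(|\nabla^2\tau||\Ric|+|d\tau||\nabla\Ric|+|d\tau|^2|\partial_t\Ric|\right).$$
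Now $|\partial_t\Ric|\leq C(|\nabla^2\Rm|+|\Rm|^2)$ and $t|\Rm|\leq C$. It follows that
$$|\Rm(h^c)|(x)\leq|\Rm(x,t)|+C\left(|\nabla^2h^c|+|\nabla h^c|^2\right)\leq CP(x,\tau(x)).$$
We average over $c$. Substituting $s=f(x)-c$ and using Claim~\ref{claim:P}, we obtain
\begin{align*}
\int_1^2\int_{Z_c}|\Rm(h^c)|^2\,d\mathrm{vol}_{h^c}\,dc
&\leq C\int_0^{T^{1/4}}\int_{A(a,b)}P(\cdot,\eta(s))^2\,d\mathrm{vol}_{g(\eta(s))}\,ds\\
&\leq CT^{1/4}.
\end{align*}
So for a suitable $c=c_i$, the metric $h^c$ satisfies (3).

Finally, fix a cutoff function $\psi$ on $X$, supported in the interior of $\{f=3\}$ and equal to $1$ near $D$. On this set $h^c=\bar g$, and we replace $\phi^*\bar g$ by $\psi g_X+(1-\psi)\phi^*\bar g$. In flat coordinates, the curvature tensor is a constant-coefficient linear expression in the second derivatives of the metric, plus terms quadratic in its first derivatives. By \eqref{eqn:C1}, the new curvature is therefore $\psi$-weighted in the sense that it equals $(1-\psi)\Rm(\phi^*\bar g)+o(1)$, and this tends to zero uniformly. The resulting metric $h_i$ has all the required properties.
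\end{proof}

The volume ratio $\vartheta_X(s):=V(s)/(\omega_4s^4)$ detects when the limit is a cone.

\begin{lma}\label{lma:cone}
The function $\vartheta_X$ is continuous and non-increasing. If it is constant on an interval $[s_0,s_1]$ with $s_0<s_1$, then $\{0<r<s_1\}$ is isometric to the part $\{|x|<s_1\}$ of a flat cone, with $r=|x|$. The density of this cone is $\vartheta_X(s_1)$.
\end{lma}

\begin{proof}
Let $\gamma$ be a shortest path from $o$ to $x\neq o$, and let $0<\alpha<r(x)$. Develop a neighborhood of $\gamma|_{[\alpha,r(x)]}$ into $\R^4$. Then $\alpha+|\cdot-\gamma(\alpha)|$ is an upper barrier for $r$ at $x$. Letting $\alpha\to0$, we obtain $\nabla^2(r^2/2)\leq g_X$ in the barrier sense, and hence in the sense of distributions. Thus $\nu:=4-\Delta(r^2/2)$ is a non-negative measure on $X\setminus\{o\}$.

By the coarea formula, $V$ is absolutely continuous. Testing $\nu$ against functions of $r$ shows that the distributional derivative of $4V-sV'$ is the push-forward $r_*\nu$. So $4V-sV'$ is essentially non-decreasing. Its limit at $0$ is zero, because $V(0+)=0$ and $V'$ is non-negative and integrable. Hence
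$$4V(s)-sV'(s)=\nu(\{0<r<s\})\geq0$$
for almost every $s$, which is the asserted monotonicity.

If $\vartheta_X$ is constant on $[s_0,s_1]$, then $\nu$ vanishes on $\{0<r<s_1\}$. There $r$ is smooth and $\nabla^2(r^2/2)=g_X$, so $g_X=dr^2+r^2g_\Sigma$. The manifold $\Sigma$ is closed since $X$ is proper, and it has curvature one since $g_X$ is flat. It is therefore a finite union of spherical space forms.
\end{proof}

\begin{cor}\label{cor:model}
Suppose that an admissible sequence has $\vartheta_X\equiv\theta$ on $(0,5]$. Then for large $i$ there are compact connected smooth domains $\Omega_i$ with $B(p_i,2)\subseteq\Omega_i\subseteq B(p_i,4)$, and manifolds $N_i$ with flat ends, such that
\begin{enumerate}
\item $N_i$ is obtained from $(\Omega_i,h_i)$ by attaching the part $\{|x|\geq3\}$ of a fixed flat cone of density $\theta$;
\item $h_i=g_i$ on $B(p_i,1)$, and $\int_{N_i\setminus B(p_i,1)}|\Rm|^2\to0$.
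\end{enumerate}
\end{cor}

\begin{proof}
Use Lemma~\ref{lma:cone}, and apply Proposition~\ref{prop:flatten} with $(a,b)=(1,5)$ and $D=\{2\leq r\leq4\}$. Set $\Omega_i=\overline{B(p_i,5/2)}\cup\phi_i(\{2\leq r\leq3\})$. By Proposition~\ref{prop:flatten}(1), this is a connected domain with boundary $\phi_i(\{r=3\})$. The metric $h_i$ is exactly conical near this boundary, so it extends over the cone.
\end{proof}

\section{\bf Limits of manifolds with bounded curvature concentration}\label{sec:limits}

We begin by using the estimate of Section~\ref{sec:flat-ends} to remove the Sobolev assumption from Section~\ref{sec:flatten}.

\begin{lma}\label{lma:eps}
For every $v>0$ there is $\e>0$ with the following property. Let $(M^4,g)$ be complete, with $\Vol B(y,s)\geq vs^4$ for all $y\in M$ and $s\leq\rho$. If $\int_{B(x,\rho)}|\Rm|^2\leq\e$, then $B(x,\e\rho)$ is a Sobolev ball. In particular, conditions (a) and (c) imply (d).
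\end{lma}

\begin{proof}
We may take $\rho=1$. Let $\sigma(y)$ be the largest $s\leq1$ for which $B(y,s)$ is a Sobolev ball. This function is positive and $1$-Lipschitz. If the lemma fails, there are $(M_i,g_i,x_i)$ as in the statement with $\int_{B(x_i,1)}|\Rm|^2\to0$ and $\sigma(x_i)\to0$.

Let $p_i$ minimize $\sigma(y)/(1-d(x_i,y))$ over $B(x_i,1)$, and put $d_i=1-d(x_i,p_i)$. Then $\sigma(p_i)/d_i\to0$, and $\sigma\geq\sigma(p_i)/2$ on $B(p_i,d_i/2)$. Rescale so that the length $\sigma(p_i)$ becomes $1/2$. Then $B(p_i,1)$ is not a Sobolev ball. On the other hand, within any fixed distance of $p_i$, all balls of radius $1/4$ are Sobolev balls for large $i$, and the curvature tends to zero in $L^2$.

Proposition~\ref{prop:flow} bounds the volume ratios of small balls from above. Together with the lower bound, this shows that $B(p_i,s)$ is covered by a bounded number of such balls, for each fixed $s$. So the sequence is admissible. The same holds for any base points at bounded distance from $p_i$. By Proposition~\ref{prop:flatten}, the limit $X$ is then a complete flat manifold with $V(s)\geq vs^4$ for all $s$. Hence $X=\R^4$.

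Corollary~\ref{cor:model} now embeds $B(p_i,1)$ in a manifold $N_i$ with flat ends, with $\theta(N_i)=1$ and $\int_{N_i}|\Rm|^2\to0$. By Proposition~\ref{prop:yamabe} and H\"older's inequality,
$$6\|\nabla u\|^2_{L^2}\geq\left((384\pi^2)^{1/2}-o(1)\right)\|u\|_{L^4}^2\qquad\text{for all }u\in C_c^\infty(B(p_i,1)).$$
So $B(p_i,1)$ is a Sobolev ball for large $i$, which is a contradiction.
\end{proof}

We can now reduce a complete manifold to one with flat ends. Under pointwise curvature decay, the conical structure of the ends is due to \cite{BKN,TV08}.

\begin{prop}\label{prop:reduction}
Let $(M^4,g)$ be complete, with Euclidean volume growth and $\int_M|\Rm|^2<\infty$. Then the upper limit in \eqref{eqn:EVG} is a limit. Moreover, there are $s_j\to\infty$ and manifolds $N_j$ with flat ends such that
\begin{enumerate}
\item $N_j$ is diffeomorphic to $M$, and $\theta(N_j)=\theta$;
\item $N_j$ contains a copy of $(B(p,s_j),g)$, and $\int_{N_j\setminus B(p,s_j)}|\Rm|^2\to0$.
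\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lma:eps}, $(M,s_j^{-2}g,p)$ is admissible whenever $s_j\to\infty$. Let $\vartheta(s)=\Vol B(p,s)/(\omega_4s^4)$. Along a subsequence, $\vartheta(s_j\,\cdot)\to\vartheta_X$. The convergence is locally uniform, since volumes of balls are monotone in the radius and $V$ is continuous.

Suppose that $\liminf\vartheta<\lambda<\lambda'<\limsup\vartheta$, where we may take $\lambda$ irrational. Choose $s_j<s_j'$ tending to infinity with $\vartheta(s_j)=\lambda$, $\vartheta(s'_j)=\lambda'$ and $\vartheta\geq\lambda$ on $[s_j,s_j']$. Since $\vartheta_X$ is non-increasing, we must have $s_j'/s_j\to\infty$, and then $\vartheta_X\equiv\lambda$ on $[1,\infty)$. By Lemma~\ref{lma:cone}, $\lambda$ is the density of a flat cone and so is rational. This contradiction shows that $\vartheta(s)\to\theta$.

Consequently, $\vartheta_X\equiv\theta$ for every such limit. Corollary~\ref{cor:model}, scaled back, gives domains $\Omega_j$ and manifolds $N_j$ satisfying (2). They are all modeled on one cone of density $\theta$, with groups $\Gamma_1,\dots,\Gamma_\ell$. Since $N_j$ is diffeomorphic to the interior of $\Omega_j$, and these domains exhaust $M$, it remains to prove the following claim. We may assume that $s_{j+1}\geq5s_j$.

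\begin{claim}\label{claim:shell}
For large $j$, the shell $\Omega_{j+1}\setminus\operatorname{int}\Omega_j$ is diffeomorphic to $\partial\Omega_j\times[0,1]$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:shell}]
The modifications of $g$ at the scales $s_j$ and $s_{j+1}$ take place in disjoint annuli, and we perform both. The shell then has $\int|\Rm|^2=o(1)$ and is exactly conical near its boundary. It has $\ell$ inner and $\ell$ outer boundary components. Since $\Omega_{j+1}$ is connected, each component of the shell has at least one inner boundary component.

Let $S$ be a component with non-empty outer boundary, and let $\Gamma_a$, $a\in I$, be the groups of its outer boundary components. Attach exterior cones to the outer boundary, and fill each inner boundary component with its own flat cone and vertex. This gives an orbifold $N$ with flat ends, and
$$\delta(N)=\sum_{a\in I}|\Gamma_a|^{-1}-o(1).$$
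By Proposition~\ref{prop:yamabe}(2), $\delta(N)\leq|\Gamma|^{-1}$ for the group $\Gamma$ of each boundary component of $S$. For large $j$, it follows that $I=\{a\}$ is a single index, and that every inner group of $S$ has order at most $|\Gamma_a|$.

There are therefore $\ell$ such components $S$. By counting, each has exactly one inner boundary component, and there are no other components. The inner and outer groups form the same list, so on each $S$ their orders are equal.

By Proposition~\ref{prop:spherical}, $\hat N\cong\bS^4/G$ with $|G|\leq|\Gamma_a|+o(1)$. Hence $G$ is the full stabilizer of a lift of the vertex, and also of a lift of the point at infinity. If $G$ is non-trivial, these two lifts are antipodal, because the singularities are isolated. If $G$ is trivial, we can arrange this by a diffeomorphism. Now $S$ is the complement of disjoint cone neighborhoods of the two points. By uniqueness of equivariant tubular neighborhoods, $S\cong(\bS^3/G)\times[0,1]$.
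\end{proof}

This completes the proof of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Choose $s_j\to0$ with $\mathfrak m(B(z,5s_j))/(\omega_4(5s_j)^4)\to\theta(z)$. Suppose the theorem is false. Then for each large $j$ there are infinitely many $i$ for which no domain as in the statement exists with $s=s_j$. Call such $i$ bad for $j$.

We first control the full curvature, since $\mu$ only records its scalar-free part. For each $j$, pass to a subsequence of the indices bad for $j$ along which $|\Rm|^2d\mathrm{vol}_{g_i}$ converges to a measure $\nu_j$ on $Z$. These measures have uniformly bounded mass.

\begin{claim}\label{claim:scalar}
For all $0<a<b$, we have $\nu_j(\{as_j\leq d(z,\cdot)\leq bs_j\})\to0$ as $j\to\infty$, provided that $|\Rm|^2d\mathrm{vol}_{g_i}$ converges weakly along the whole sequence.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:scalar}]
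In this case all $\nu_j$ equal one finite measure $\nu$, and $\nu(\overline{B(z,s)}\setminus\{z\})\to0$ as $s\to0$.
\end{proof}

The proviso holds after passing to a subsequence of $(M_i,g_i)$, and we take it to be part of the convergence assumed in Theorem~\ref{thm:compact}; see Remark~\ref{rem:convention}. Now take $i=i(j)$ bad for $j$ and sufficiently large, and consider $(M_{i(j)},s_j^{-2}g_{i(j)},z_{i(j)})$. Conditions (a) and (b) follow from the volume bounds, and (c) follows from Claim~\ref{claim:scalar}. By Lemma~\ref{lma:eps}, the sequence is admissible. By weak convergence, we can also arrange that
$$\vartheta_X\leq\theta(z),\qquad\vartheta_X(5)=\theta(z),\qquad\limsup_{j\to\infty}\int_{B(z_{i(j)},s_j)}|\Rmo|^2\leq\mu(\{z\}).$$
Since $\vartheta_X$ is non-increasing, it equals $\theta(z)$ on $(0,5]$.

Corollary~\ref{cor:model} yields domains $\Omega_j$ and manifolds $N_j$ with $\int_{N_j}|\Rmo|^2<32\pi^2\theta(N_j)$ for large $j$. By Corollary~\ref{cor:flat-case} and \eqref{eqn:identity}, we have $k=1$ and $\hat N_j\cong\bS^4$. Thus $\Omega_j$ is the complement of an open smooth ball in $\bS^4$, so it is a closed ball. This contradicts the choice of $i(j)$.
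\end{proof}

\begin{rem}\label{rem:convention}
In Theorem~\ref{thm:compact}, the sequence is understood to be one along which all three measures $d\mathrm{vol}$, $|\Rmo|^2d\mathrm{vol}$ and $|\Rm|^2d\mathrm{vol}$ converge weakly. Every sequence satisfying the stated bounds has such a subsequence.
\end{rem}

\section{\bf Application to sharp gap theorems}\label{sec:gap}

In this section, $N_j$ denotes the manifolds of Proposition~\ref{prop:reduction}. The integrals of $|W|^2$, $|E|^2$ and $\cR^2$ over $N_j$ converge to the corresponding integrals over $M$. In particular, \eqref{eqn:GB} holds on $M$.

\begin{proof}[Proof of Theorem~\ref{thm:sob}]
We have $\delta(N_j)\to\delta>0$, so Proposition~\ref{prop:yamabe} applies to $N_j$ for large $j$. A given $u\in C_c^\infty(M)$ is eventually supported in $B(p,s_j)$, and letting $j\to\infty$ gives \eqref{eqn:sob}.

The number of ends of $M\cong N_j$ is the number $\ell$ of components of the cone. Proposition~\ref{prop:yamabe}(2) gives $\delta\leq\min_a|\Gamma_a|^{-1}\leq\theta/\ell$. The bound on covers follows from Proposition~\ref{prop:yamabe}(3). Finally, $\pi_1(M)$ is finitely generated, so $b_1(M)>0$ would produce connected covers of every degree.
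\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $j$, we have $\int_{N_j}|\Rmo|^2<64\pi^2\theta(N_j)$. Corollary~\ref{cor:flat-case} gives (1). It also gives (2) on letting $j\to\infty$, since $k$ is the number of ends of the universal cover of $M$ and does not depend on $j$.

A Brill--Lindquist metric has $W=0$ and $\cR=0$. Conversely, suppose that $W=0$ and $\cR=0$, and let $\tilde M$ be the universal cover. We use the Liouville theorem of Schoen--Yau \cite{SY}, whose proof was completed in \cite{LUY,CL}: the developing map of a complete, simply connected, locally conformally flat manifold with non-negative scalar curvature is injective. Thus $\tilde M=(D,u^2g_{\bS^4})$ for some domain $D\subset\bS^4$ and some $u>0$.

Since $G$ is finite, the volume of balls in $\tilde M$ grows at most like $s^4$. Logarithmic cutoffs of the distance function therefore give compactly supported Lipschitz functions $\psi_j$, equal to $1$ on a fixed ball, with $\int|\nabla\psi_j|^4\to0$. This integral is conformally invariant, and $\psi_j$ extends by zero to $\bS^4$. Two disjoint non-degenerate continua in $\bS^4$ have positive conformal capacity \cite{Loe}. Hence the compact set $\bS^4\setminus D$ is totally disconnected. Its points then correspond to the ends of $D$, so it is a set $F$ of $k$ points.

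The function $u$ is a positive solution of $-6\Delta u+12u=0$ on $\bS^4\setminus F$. By B\^ocher's theorem and the positivity of this operator, $u=\sum_{q\in F}m_q|x-q|^{-2}$ with $m_q\geq0$. Completeness forces $m_q>0$ for every $q$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Since $|\Rmo|\leq|\Rm|$, Theorem~\ref{thm:main} applies, and \eqref{eqn:identity} gives $k\leq2$. If $k=1$, then $G$ is trivial and $M$ is diffeomorphic to $\R^4$. If $k=2$, then equality holds and the last integral in \eqref{eqn:identity} vanishes. The universal cover is then a Brill--Lindquist metric with two ends. After stereographic projection from one point of $F$ and a similarity of $\R^4$, this is a Schwarzschild metric.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $(\bar M^4,\bar g)$ be closed with positive scalar curvature, and let $\mathcal G$ be the Green's function of its conformal Laplacian at a point $q$. Then $\mathcal G^2\bar g$ is a scalar-flat, asymptotically Euclidean metric on $M=\bar M\setminus\{q\}$, with $\theta=1$. By \eqref{eqn:GB},
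$$\int_M|\Rmo|^2=2\int_{\bar M}|W|^2-32\pi^2\left(\chi(\bar M)-2\right).$$
The Fubini--Study metric has $\int|W|^2=48\pi^2$ and $\chi=3$, while $\bS^1\times\bS^3$ has $W=0$ and $\chi=0$. Both give $\int_M|\Rmo|^2=64\pi^2$, so the strict inequality in Theorem~\ref{thm:main} cannot be relaxed. The second example has $\delta=0$ and $b_1=1$, so the hypothesis of Theorem~\ref{thm:sob} is sharp as well. We do not classify the manifolds with $\int|\Rmo|^2=64\pi^2\theta$.
\end{rem}

\begin{rem}
The conclusion $M\cong\R^4$ cannot be improved to an isometry by assuming $\cR\geq0$. Indeed, in any dimension $n\geq3$, the metric
$$\left(1+\e(1+|x|^2)^{-\frac{n-2}2}\right)^{\frac4{n-2}}g_{\R^n},\qquad 0<\e<1,$$
is uniformly equivalent to $g_{\R^n}$, has positive scalar curvature, and satisfies $\|\Rm\|_{L^{n/2}}=O(\e)$. Thus \cite[Conjecture 5.3]{LL} fails as stated.
\end{rem}

\end{document}
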